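\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal regularity in planar transport]{The Optimal Modulus of Continuity in Planar Optimal Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J96, 49Q22.}
\keywords{Optimal transportation, Monge--Amp\`ere equation, boundary regularity}

\begin{abstract}
We determine the optimal modulus of continuity of quadratic cost transport maps between arbitrary bounded convex planar domains. If the oscillation ratio of the densities is at most $K>1$, the map and its inverse are H\"older continuous up to the boundary with exponent $\arctan(K^{-1/4})/\arctan(K^{1/4})$. This exponent is best possible. It is also the sharp interior exponent for the planar Monge--Amp\`ere equation with pinched right-hand side, and it holds on the regular set of a transport between nonconvex domains. For uniform densities we show that the map is log-Lipschitz, which is optimal already for two squares. The proofs take place in the mixed domain given by the partial Legendre transform.
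\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega=\{(x,y)\}$ and $\Lambda=\{(p,q)\}$ be bounded planar domains carrying probability densities $\mu$ and $\nu$. By Brenier's theorem \cite{Brenier}, the optimal transport map for the quadratic cost is the gradient $T=\nabla u$ of a convex function. Its regularity depends on the shape of the domains and on the oscillation of the densities. We measure the oscillation by a number $K$ such that
\begin{equation}\label{eq:K}
\frac{\sup_\Omega\mu}{\inf_\Omega\mu}\cdot\frac{\sup_\Lambda\nu}{\inf_\Lambda\nu}\le K .
\end{equation}

Caffarelli proved that $T$ is locally H\"older continuous when $\Lambda$ is convex \cite{Caf91,Caf92a}, and H\"older continuous up to the boundary when both domains are convex \cite{Caf92b}. The exponent is not identified by these proofs. Forzani and Maldonado \cite{FM} gave an explicit interior exponent, and the examples of Wang \cite{Wang} show that the best exponent tends to zero as $K\to\infty$. On the Sobolev scale, De Philippis, Figalli and Savin \cite{DFS} obtained interior $W^{2,1+\eps}$ estimates for $u$, and Lu, Yan, Yu and Zhou \cite{LYYZ} recently found the optimal interior Sobolev exponent in the plane. To our knowledge the optimal H\"older exponent has not been determined for any $K>1$, even in the interior.

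For smoother data, boundary regularity goes back to Delano\"e \cite{Delanoe}, Caffarelli \cite{Caf96} and Urbas \cite{Urbas}; see also Chen, Liu and Wang \cite{CLW}. For uniform densities on arbitrary convex planar domains, Savin and Yu \cite{SY} proved that $T\in C^{1-\eps}(\overline\Omega)\cap W^{1,1/\eps}(\Omega)$ for every small $\eps>0$. This was extended to all dimensions by Collins and Tong \cite{CT}, and to continuous densities by Chen, Li and Wang \cite{ChenLiWang}. It is well known that $T$ can fail to be Lipschitz at a corner. Collins, Firester and Tong \cite{CFT} study optimal regularity through degenerations of convex cones. Three questions arise.
\begin{enumerate}[label=\Roman*.]
\item What is the best H\"older exponent for a given $K$?
\item Does the exponent get worse at the boundary of a rough convex domain?
\item For uniform densities, which modulus of continuity replaces $C^{1-\eps}$?
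\end{enumerate}
We answer all three in the plane.

We start from the framework of Rakshit and Sen \cite{RS}. They parametrize the graph of $T$ by $z=x+iq$, which ranges over a \emph{mixed domain} $D$. For uniform densities on domains of equal area, the \emph{generator} $f=p+iy$ is holomorphic in $D$ and $\Rea f'>0$. They use this to construct and characterize transports that are smooth up to the boundary. We use the mixed domain to obtain a priori estimates when neither the domains nor the densities are smooth. Set
\begin{equation}\label{eq:alpha}
\alpha_K=\frac{\arctan K^{-1/4}}{\arctan K^{1/4}} .
\end{equation}

\begin{thm}\label{thm:holder}
Let $\Omega,\Lambda\subset\R^2$ be convex domains, each containing a disk of radius $1/R_0$ and having diameter at most $R_0$. Let $\mu,\nu$ be measurable probability densities satisfying \eqref{eq:K} with $K>1$. Then $T$ extends to a homeomorphism of the closures, and for all $X_1,X_2\in\overline\Omega$, with $Y_i=T(X_i)$,
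\begin{equation}\label{eq:main}
(X_1-X_2)\cdot(Y_1-Y_2)\ge c\,\bigl(|X_1-X_2|+|Y_1-Y_2|\bigr)^{1+1/\alpha_K},
\end{equation}
where $c=c(K,R_0)>0$. In particular,
$$T\in C^{\alpha_K}(\overline\Omega),\qquad T^{-1}\in C^{\alpha_K}(\overline\Lambda).$$
For every $K>1$ there is an example, with $\nu$ constant, in which $T$ has no larger H\"older exponent at an interior point.
\end{thm}

Thus the endpoint exponent is attained, and nothing is lost at the boundary of any convex domain. We have $\alpha_K=1-\frac1\pi\log K+O(\log^2K)$ as $K\downarrow1$, and $\alpha_K\sim\frac2\pi K^{-1/4}$ as $K\to\infty$. For comparison, the generator is $\sqrt K$-quasiconformal, and this fact alone suggests only the exponent $K^{-1/2}$.

The interior statement needs no convexity of the domains.

\begin{thm}\label{thm:interior}
Let $u$ be a convex Alexandrov solution of $m\le\det D^2u\le Km$ in an open set $U\subset\R^2$, where $m>0$ and $K>1$. Then $u\in C^{1,\alpha_K}_{\rm loc}(U)$, and the exponent is optimal.
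\end{thm}

For nonconvex targets $T$ can be discontinuous \cite{Caf92a,RS}. Figalli \cite{Fig10} showed that, for arbitrary bounded open sets with densities bounded away from zero and infinity, there is an open set $\Omega'\subset\Omega$ of full measure on which $u$ is an Alexandrov solution of $\det D^2u=\mu/\nu(\nabla u)$. If $\Lambda$ is convex one can take $\Omega'=\Omega$ \cite{Caf92a}. Theorem \ref{thm:interior} therefore gives the following.

\begin{cor}
For arbitrary bounded open sets $\Omega,\Lambda\subset\R^2$ and densities satisfying \eqref{eq:K} with $K>1$, we have $T\in C^{\alpha_K}_{\rm loc}(\Omega')$.
\end{cor}

Next we treat uniform densities, the setting of \cite{RS,SY}.

\begin{thm}\label{thm:log}
Let $\Omega,\Lambda\subset\R^2$ be bounded convex domains with uniform densities. There is $C=C(\Omega,\Lambda)$ such that
\begin{equation}\label{eq:loghess}
|DT(X)|\le C\log\frac{C}{\dist(X,\partial\Omega)}\qquad(X\in\Omega),
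\end{equation}
\begin{equation}\label{eq:loglip}
|T(X_1)-T(X_2)|\le C|X_1-X_2|\log\frac C{|X_1-X_2|}\qquad(X_1,X_2\in\overline\Omega).
\end{equation}
Both rates are attained when $\Omega$ is a square and $\Lambda$ is its rotation by $\pi/4$.
\end{thm}

In particular $DT$ is exponentially integrable on $\Omega$. We do not claim that the constant in Theorem \ref{thm:log} depends only on $R_0$.

Theorem \ref{thm:holder} rests on a monotonicity formula in the mixed domain. The Jacobians of the maps from $D$ to the source and to the target satisfy a linear equation of adjoint type. Adjoint equations in partial Legendre coordinates have been used for interior estimates in \cite{LYYZ,WZ}. We test the equation against an explicit extremal fundamental solution. Convexity gives the resulting boundary term a good sign except on four arcs. Along each of these arcs the slope changes monotonically with the scale, and this makes the error summable. The formula is different from that of \cite{CT}. Its weight, like the extremal example, has the checkerboard structure found by Piccinini and Spagnolo \cite{PS} for isotropic linear equations.

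For Theorem \ref{thm:log} we observe that, on the boundary, $\Ima f'$ lies between the slope of the tangent to $\partial\Omega$ and the slope of the normal to $\partial\Lambda$. The resulting one-sided bounds control $\Rea f'$ by a logarithm.

\subsection{Minimal Lagrangian diffeomorphisms}
For uniform densities on domains of equal area, $T$ preserves area and its graph is a holomorphic curve. It is therefore a minimal Lagrangian diffeomorphism in the sense of Wolfson \cite{Wolfson}. Theorem \ref{thm:log} gives the optimal boundary regularity of this diffeomorphism in the class of all convex domains.

The paper is organized as follows. Section \ref{sec:prelim} fixes notation and recalls the mixed domain. Section \ref{sec:scales} describes the graph of $T$ at each scale. Section \ref{sec:examples} contains the two extremal examples. We prove the monotonicity formula in Section \ref{sec:mono}, Theorems \ref{thm:holder} and \ref{thm:interior} in Section \ref{sec:holder}, and Theorem \ref{thm:log} in Section \ref{sec:log}.

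\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, positive constants $c,C$ depend only on $K$ and $R_0$, and $A\approx B$ means $cB\le A\le CB$. We write $J$ for the counterclockwise rotation by $\pi/2$. For $K>1$ put
\begin{equation}\label{eq:constants}
\kappa=\sqrt K,\qquad \theta=\arctan\kappa^{-1/2},\qquad N=\frac{\pi}{2\theta},\qquad\gamma=N-2>0 .
\end{equation}
Then $N=1+1/\alpha_K$.

\subsection{Normalization}
The quotient $\mu(X)/\nu(Y)$ takes values in an interval $[m,Km]$ that contains $|\Lambda|/|\Omega|$. After dilating $\Lambda$ by a factor $\approx1$, we may assume that
\begin{equation}\label{eq:pinch}
\kappa^{-1}\le\mu(X)/\nu(Y)\le\kappa .
\end{equation}

We call the data \emph{smooth} if both domains are smooth and uniformly convex and both densities are smooth and positive on the closures. In this case $T$ is a smooth diffeomorphism of the closures and $DT>0$ \cite{Delanoe,Caf96,Urbas}.

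\subsection{The mixed domain}
Let $\Gamma$ be the graph of $T$ over $\overline\Omega$, with points $P=(X,Y)$, $X=(x,y)$, $Y=(p,q)$. Put $z=x+iq$, $f=p+iy$ and
$$H(P_1,P_2)=(X_1-X_2)\cdot(Y_1-Y_2)=\Rea\bigl((f_1-f_2)\overline{(z_1-z_2)}\bigr).$$
Suppose $T$ is a homeomorphism of the closures and is strictly monotone, that is, $H(P_1,P_2)>0$ for $P_1\ne P_2$. Then $P\mapsto z$ is injective, and it maps $\Gamma$ onto the closure of a Jordan domain $D$. We regard $X,Y,f$ as functions of $z\in\overline D$.

Where $u$ is smooth, differentiating $(p,q)=\nabla u(x,y)$ with respect to $x$ and $q$ gives
\begin{equation}\label{eq:vw}
w:=y_q=\frac1{u_{yy}},\qquad v:=p_x=\frac{\det D^2u}{u_{yy}},\qquad y_x=-p_q=-\frac{u_{xy}}{u_{yy}} .
\end{equation}
The Jacobians of $z\mapsto X$ and $z\mapsto Y$ are $w$ and $v$. By \eqref{eq:pinch},
\begin{equation}\label{eq:cone}
\kappa^{-1}w\le v\le\kappa w .
\end{equation}
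If $\det D^2u=1$, then \eqref{eq:vw} says that $f$ is holomorphic. Writing $f'=a+ib$, we have in that case
\begin{equation}\label{eq:trace}
a=\frac1{u_{yy}}>0,\qquad \tr DT=\frac{1+|f'|^2}{a}\ge a .
\end{equation}

\subsection{Complex analysis}
We use Carath\'eodory's extension theorem for conformal maps onto Jordan domains, and two facts from \cite{Duren}.

First, suppose a holomorphic function on the disk is continuous up to the boundary and has boundary values of bounded variation. Then its derivative belongs to the Hardy space $H^1$, and the nontangential limits of the derivative are obtained almost everywhere by differentiating the boundary values.

Second, a holomorphic function that is not identically zero, and either belongs to $H^1$ or has positive real part, has finite nonzero nontangential limits almost everywhere.

\section{The graph at each scale}\label{sec:scales}

In this section $T=\nabla u:\overline\Omega\to\overline\Lambda$ is a strictly monotone homeomorphism and \eqref{eq:pinch} holds. Fix a \emph{base point} $P_0\in\Gamma$, possibly on the boundary, and translate it to the origin. Normalize $u(0)=0$, and let $u^*$ be the Legendre transform of $u$. Then $u,u^*\ge0$, and on $\Gamma$
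$$H:=H(\cdot,P_0)=X\cdot Y=u(X)+u^*(Y).$$
Let $\bar h=\diam\Omega\cdot\diam\Lambda$. For $0<h\le\bar h$ set
$$S_h=\{X\in\overline\Omega:u\le h\},\qquad S_h^*=\{Y\in\overline\Lambda:u^*\le h\},\qquad\Gamma_h=\{P\in\Gamma:H\le h\}.$$
The sets $S_h$ and $S_h^*$ are convex, and $\Gamma_h\subset S_h\times S_h^*$. We write $|\Gamma_h|$ for the area of the projection of $\Gamma_h$ to $\overline\Omega$.

\subsection{Sections}
The next lemma is essentially due to Caffarelli \cite{Caf92b,Caf96}; see also \cite{SY,CT}. We give a direct proof in the form that we need.

\begin{lem}\label{lem:sections}
For $0<h\le\bar h$ there are ellipses $E_h=E_h(P_0)$, centered at the origin and of area $\pi h$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $S_h\subset CE_h$, $S_h^*\subset CJE_h$ and $|\Gamma_h|\approx h$. The translate of $cE_h$ to the centroid of $S_h$ lies in $S_h$.
\item $c\eps E_h\subset E_{\eps h}\subset C\eps^cE_h$ for $0<\eps\le1$.
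\item $H\le Cu$ on $\Gamma$. If $P\in\Gamma$ and $u(X)\le h$, then $cE_h(P_0)\subset E_h(P)\subset CE_h(P_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: area.} If $X\in S_h$, then $\frac X2\cdot T(\frac X2)\le u(X)-u(\frac X2)\le h$. So the projection of $\Gamma_h$ contains $\frac12S_h$. The same holds on the target side, and therefore $|S_h|\approx|\Gamma_h|\approx|S_h^*|$.

Let $d=\max_{S_h}|X|$ and $d^*=\max_{S_h^*}|Y|$. Since $H\le C|X|$ and $H\le C|Y|$, we have $d,d^*\ge ch$. On $\Gamma_h$ we have $H\le d^*|X|$. By continuity along segments from the origin, $S_h$ contains $\overline\Omega\cap B_{h/d^*}$, and hence a disk of radius $ch/d^*$. Convexity gives $|S_h|\ge chd/d^*$. Likewise $|S_h^*|\ge chd^*/d$. Multiplying, we get $|S_h|\ge ch$.

\emph{Step 2: polarity.} We claim that
\begin{equation}\label{eq:polar}
|X\cdot Y|\le Ch\qquad\text{for all }X\in S_h,\ Y\in S_h^* .
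\end{equation}
Shrink $S_h$ and $S_h^*$ by the factor $1-\delta$ about their centroids. This removes at most the fraction $2\delta$ of each area. By Step 1, for some $\delta\approx1$ there is $(X_1,Y_1)\in\Gamma_h$ with $X_1$ and $Y_1$ in the shrunken sets. A nonnegative affine function on $S_h$ is at most $3/\delta$ times its value at $X_1$, and similarly for $S_h^*$ and $Y_1$. The function $2h-X\cdot Y$ is affine in each variable, and it is nonnegative on $S_h\times S_h^*$ by Young's inequality. Hence it is at most $(3/\delta)^2(2h-X_1\cdot Y_1)\le Ch$. This proves \eqref{eq:polar}.

Let $E$ be the John ellipse of the convex hull of $S_h\cup(-S_h)$. Since $0\in S_h$, we have $|E|\approx|S_h|$. By \eqref{eq:polar}, $S_h^*\subset ChE^\circ$, so $|S_h^*|\le Ch^2/|E|$. It follows that $|E|\approx h$. Let $E_h$ be the dilate of $E$ with area $\pi h$, so that $hE_h^\circ=JE_h$. Statement (i) follows. Comparing areas, we also see that the symmetric convex hulls of $S_h$ and $S_h^*$ contain $cE_h$ and $cJE_h$, respectively.

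Applying \eqref{eq:polar} at an arbitrary base point gives the quasi-triangle inequality
\begin{equation}\label{eq:triangle}
H(P_1,P_2)\le C\bigl(H(P_1,P_3)+H(P_3,P_2)\bigr).
\end{equation}

\emph{Step 3: proof of (iii).} Let $P=(X,Y)\in\Gamma$ have $H=h>0$, and suppose $u(X)\le\delta^2h$ with $0<\delta<1$. Let $P_1\in\Gamma$ lie over $X_1=(1-\delta)X$. Then $\delta X\cdot Y_1\le u(X)-u(X_1)\le\delta^2h$, so $0\le X\cdot Y_1\le\delta h$. Thus $H(P_0,P_1)\le\delta h$ and $H(P_1,P)\le\delta h$. By \eqref{eq:triangle}, $\delta\ge c$. This proves $H\le Cu$.

If $u(X)\le h$, then \eqref{eq:triangle} shows that the set $S_h$ based at $P$ lies in the set $S_{Ch}$ based at $P_0$. The latter lies in $CS_h$ by convexity. Hence $E_h(P)\subset CE_h(P_0)$. The reverse inclusion follows because the areas are equal.

\emph{Step 4: proof of (ii).} The first inclusion follows from $\eps S_h\subset S_{\eps h}$. By Step 3, $u^*=H-u\le(1-c)\,Y\cdot\nabla u^*$. Integrating along rays gives $u^*(\tau Y)\le\tau^{1+c_1}u^*(Y)$ for $0<\tau\le1$, with some $c_1\approx1$. Take $\tau^{1+c_1}=\eps$, so that $\tau S_h^*\subset S^*_{\eps h}$. Now \eqref{eq:polar} at height $\eps h$ gives $|X\cdot Y|\le C\tau^{c_1}h$ for $X\in S_{\eps h}$ and $Y\in S_h^*$. Hence $S_{\eps h}\subset C\tau^{c_1}E_h$.
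\end{proof}

\subsection{Sections in mixed coordinates}
Write
$$E_h=\Bigl\{\frac{x^2}{r^2}+\frac{r^2(y-sx)^2}{h^2}\le1\Bigr\},\qquad r=r(h),\quad s=s(h).$$
Thus $r(h)$ is the horizontal half-width of $E_h$. Since $f-isz=(p+sq)+i(y-sx)$, Lemma \ref{lem:sections}(i) gives
\begin{equation}\label{eq:box}
|z|\le Cr(h),\qquad|f-is(h)z|\le Ch/r(h)\qquad\text{on }\Gamma_h .
\end{equation}
We have $H=\Rea\bigl((f-isz)\bar z\bigr)$ for every real $s$. Applying \eqref{eq:box} with $h=H$, and using Lemma \ref{lem:sections}(ii), we obtain
\begin{equation}\label{eq:radius}
|z|\approx r(H)\quad\text{on }\Gamma\setminus\{P_0\},\qquad c\eps\,r(h)\le r(\eps h)\le C\eps^c\,r(h).
\end{equation}

\section{Examples}\label{sec:examples}

\subsection{A checkerboard}\label{ex:checker}
Let $K>1$. On the square $D=(-1,1)^2$ define
$$\phi(x,q)=\Rea\bigl(|q|+ix/\sqrt\kappa\bigr)^N\quad\text{for }|x|\le|q|,\qquad\phi(x,q)=-\phi(q,x)\quad\text{for }|q|\le|x| .$$
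The argument of $|q|+ix/\sqrt\kappa$ ranges over $[-\theta,\theta]$, and $N\theta=\pi/2$. So $\phi$ vanishes on the diagonals, and the odd reflection across them is $C^{1,1}$.

Put $y=\phi_q$ and $p=-\phi_x$. For $|x|<|q|$,
$$w=\phi_{qq}=N(N-1)\Rea\bigl(|q|+ix/\sqrt\kappa\bigr)^{\gamma}>0,\qquad v=-\phi_{xx}=w/\kappa .$$
For $|q|<|x|$ we have $v=\kappa w>0$. Hence $z\mapsto X$ and $z\mapsto Y$ are homeomorphisms of $D$, locally bi-Lipschitz away from the origin, onto
$$\Omega=\{|x|<1,\ |y|<\psi(x)\},\qquad\Lambda=\{|q|<1,\ |p|<\psi(q)\},$$
where $\psi(x)=N\Rea(1+ix/\sqrt\kappa)^{N-1}>0$. Since $|N-3|\theta<\pi/2$,
$$\psi''(x)=-\kappa^{-1}N(N-1)(N-2)\Rea(1+ix/\sqrt\kappa)^{N-3}<0 .$$
So both domains are convex.

The function $u(x,y)=\max_{|q|\le1}\bigl(yq-\phi(x,q)\bigr)$ is convex, because $\phi$ is concave in $x$. It satisfies $\nabla u(X(z))=Y(z)$, and $\det D^2u=v/w$ takes the two values $\kappa^{\pm1}$. Thus $T=\nabla u$ is the optimal map from a density proportional to $\det D^2u$ to the uniform density on $\Lambda$, and \eqref{eq:K} holds. On the vertical axis,
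$$T(0,y)=\bigl(0,(y/N)^{\alpha_K}\bigr),\qquad0\le y<N .$$
This proves the optimality statements in Theorems \ref{thm:holder} and \ref{thm:interior}.

\subsection{Two squares}\label{ex:squares}
Let $\Omega=\{|x|+|y|<1\}$ and $\Lambda=(-2^{-1/2},2^{-1/2})^2$, with uniform densities. The map $T$ is a strictly monotone homeomorphism of the closures (Theorem \ref{thm:holder}), and it commutes with reflection in the vertical axis. So it sends the bottom vertex of $\Omega$ to the midpoint of the bottom side of $\Lambda$. Translate these two points to the origin.

Near the origin, $D$ is then the half-plane $\{q>0\}$, and $\Ima f=|x|$ on the real axis. The function $\frac2\pi z\bigl(1-\log(z/i)\bigr)$ has the same imaginary part there. By Schwarz reflection, the difference of the two extends holomorphically across the origin. Hence
$$p=\frac2\pi\,x\log\frac1{|x|}+O(|x|)\quad\text{at the points }(x,|x|)\in\partial\Omega,\qquad \Rea f'=\frac2\pi\log\frac1{|z|}+O(1).$$
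The first formula shows that \eqref{eq:loglip} is sharp. The second, together with \eqref{eq:trace}, shows that \eqref{eq:loghess} is sharp along the vertical axis.

\section{A monotonicity formula}\label{sec:mono}

In this section $K>1$, the data are smooth, and the base point is at the origin. For $\Psi\in C^{1,1}(\R^2)$ write
$$L\Psi=w\Psi_{xx}+v\Psi_{qq},\qquad|\nabla\Psi|_L^2=w\Psi_x^2+v\Psi_q^2 .$$
By \eqref{eq:vw}, $d(\Psi_x\,dy-\Psi_q\,dp)=L\Psi\,dx\wedge dq$. Therefore
\begin{equation}\label{eq:stokes}
\int_DL\Psi\,dx\,dq=\oint_{\partial D}\Psi_x\,dy-\Psi_q\,dp .
\end{equation}
The positive orientation of $\partial D$ induces the positive orientations of $\partial\Omega$ and $\partial\Lambda$.

\subsection{The extremal weight}
On $\R^2\setminus\{0\}$ define
$$\Phi(x,q)=\Rea\bigl(|q|+ix/\sqrt\kappa\bigr)^{-\gamma}\quad\text{for }|x|\le|q|,\qquad\Phi(x,q)=\Phi(q,x)\quad\text{for }|q|\le|x| .$$
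This function is positive, because $\gamma\theta<\pi/2$. Let $\rho=\Phi^{-1/\gamma}$, which is homogeneous of degree one.

\begin{lem}\label{lem:weight}
We have $\rho^2\in C^{1,1}(\R^2)$, $\rho\approx|z|$ and $|\nabla\rho|_L^2\approx w$. Moreover, almost everywhere,
\begin{equation}\label{eq:weight}
0\le\frac{\rho\rho_x}x\le C,\qquad0\le\frac{\rho\rho_q}q\le C,\qquad L(\rho^2/2)\le N|\nabla\rho|_L^2 .
\end{equation}
\end{lem}

\begin{proof}
By symmetry it suffices to work in the sector $|x|\le q$. Write $q+ix/\sqrt\kappa=\lambda e^{i\varphi}$ with $|\varphi|\le\theta$. Then
$$\Phi_x=-\frac\gamma{\sqrt\kappa}\lambda^{1-N}\sin(N-1)\varphi,\qquad\Phi_q=-\gamma\lambda^{1-N}\cos(N-1)\varphi,$$
$$\Phi_{qq}=-\kappa\Phi_{xx}=\gamma(\gamma+1)\lambda^{-N}\cos N\varphi\ge0 .$$
On the diagonal $\varphi=\theta$ we have $\Phi_x=\Phi_q$, because $N\theta=\pi/2$ and $\tan\theta=\kappa^{-1/2}$. So the even reflection is $C^{1,1}$ away from the origin. The first two bounds in \eqref{eq:weight} follow from the formulas for $\Phi_x$ and $\Phi_q$. Euler's identity gives $|\nabla\rho|\approx1$.

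By \eqref{eq:cone}, $L\Phi=(v-w/\kappa)\Phi_{qq}\ge0$. Since $\Phi=\rho^{-\gamma}$, this reads $\rho L\rho\le(\gamma+1)|\nabla\rho|_L^2$. Adding $|\nabla\rho|_L^2$ to both sides gives the last bound.
\end{proof}

For $0<t\le\bar t:=\max_{\overline D}\rho$, put $D_t=\{z\in\overline D:\rho\le t\}$ and
$$M(t)=t^{-N}\int_{D_t}|\nabla\rho|_L^2\,dx\,dq,\qquad B(t)=\int_{\partial D\cap D_t}(x\,dy)_-+(q\,dp)_+ .$$
Since $w$ is the Jacobian of $z\mapsto X$,
\begin{equation}\label{eq:mass}
M(t)\approx t^{-N}|X(D_t)| .
\end{equation}

\begin{prop}\label{prop:mono}
For $0<t_1<t_2\le\bar t$,
$$M(t_2)\le M(t_1)+C\int_{t_1}^{t_2}B(t)\,t^{-N-1}\,dt .$$
\end{prop}

\begin{proof}
Let
$$k(\rho)=\bigl(\max(\rho,t_1)^{-N}-t_2^{-N}\bigr)_+=N\int_{t_1}^{t_2}\mathbf 1_{\{\rho<t\}}\,t^{-N-1}\,dt,$$
and let $\Psi$ be the function of $\rho$ with $\nabla\Psi=-k(\rho)\rho\nabla\rho$. Then $\Psi\in C^{1,1}(\R^2)$. By \eqref{eq:weight},
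$$L\Psi\ge-(Nk+\rho k')|\nabla\rho|_L^2=N\bigl(t_2^{-N}\mathbf 1_{\{\rho<t_2\}}-t_1^{-N}\mathbf 1_{\{\rho<t_1\}}\bigr)|\nabla\rho|_L^2 .$$
So the left side of \eqref{eq:stokes} is at least $N(M(t_2)-M(t_1))$. By \eqref{eq:weight} again, the right side is at most $C\oint_{\partial D}k(\rho)\bigl((x\,dy)_-+(q\,dp)_+\bigr)$. Inserting the integral formula for $k$ completes the proof.
\end{proof}

\subsection{The boundary term}
Put $\ell(t)=\max_{D_t}|f|$.

\begin{lem}\label{lem:arcs}
There are at most four positive nonincreasing functions $m_j$ on $(0,\infty)$ such that
$$B(t)\le C\sum_j\min\Bigl(m_j(t)\,t^2,\ \frac{\ell(t)^2}{m_j(t)}\Bigr).$$
\end{lem}

\begin{proof}
The lower boundary of $\Omega$ is the graph of a convex function that is nonpositive at $x=0$. On it, $x\,dy<0$ only along the arc between the line $x=0$ and the lowest point of $\overline\Omega$. Similarly, on the upper boundary, $x\,dy<0$ only between the line $x=0$ and the highest point.

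On each of these two arcs $|y|=\chi(|x|)$, where $\chi$ is concave and increasing and $\chi(0)\ge0$. We discard an arc if it is a single point. Otherwise we extend $\chi$ by a constant beyond the end of the arc. The quotient $\chi(\xi)/\xi$ is then positive and nonincreasing on $(0,\infty)$. Choose $C_1$ with $|z|\le C_1\rho$, and set $m(t)=\chi(C_1t)/(C_1t)$.

Let $\xi\le C_1t$ be the largest value of $|x|$ on the part of the arc that corresponds to points of $D_t$. The contribution of the arc to $B(t)$ is at most $\xi\chi(\xi)$. Since $\chi$ is nondecreasing, $\xi\chi(\xi)\le C_1^2t^2m(t)$. Since $\chi(\xi)\le\ell(t)$ and $\chi(\xi)\ge m(t)\xi$, we also have $\xi\chi(\xi)\le\ell(t)^2/m(t)$.

The rotation $(p,q)\mapsto(q,-p)$ turns $(q\,dp)_+$ into an expression of the form $(x\,dy)_-$. The same argument therefore applies to $\partial\Lambda$, and gives two more arcs.
\end{proof}

\section{Sharp H\"older estimates}\label{sec:holder}

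\subsection{Growth of the generator}
We keep the assumptions of Section \ref{sec:mono}.

\begin{lem}\label{lem:linear}
For every $0<t\le\bar t$ there is $s\in\R$ such that
$$\max_{D_t}|f-isz|\le Ct^{N-1}M(t).$$
\end{lem}

\begin{proof}
Since $\overline D$ is connected, it contains a point with $\rho=t$. Let $h$ be the value of $H$ at that point. By \eqref{eq:radius}, $r(h)\approx t$ and $\Gamma_{ch}\subset D_t\subset\Gamma_{h'}$, where $h'=\min(Ch,\bar h)$ and we identify $\Gamma$ with $\overline D$. The first inclusion and Lemma \ref{lem:sections}(i) give $h\le C|X(D_t)|$. The second inclusion and \eqref{eq:box} give $|f-is(h')z|\le Ch/t$ on $D_t$. We conclude by \eqref{eq:mass}.
\end{proof}

\begin{prop}\label{prop:growth}
We have $\ell(t)\ge c\,t^{N-1}$ for $0<t\le\bar t$.
\end{prop}

\begin{proof}
Set $g(t)=t^{1-N}\ell(t)>0$. We first compare $g$ with $M$. The set $X(D_t)$ lies in a rectangle with sides $Ct$ and $2\ell(t)$, so
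\begin{equation}\label{eq:Mg}
M(t)\le Cg(t).
\end{equation}
For the other direction, let $0<\tau<1$ and take $s$ from Lemma \ref{lem:linear}. Evaluating at a point with $\rho=\tau t$, we get $c|s|\tau t\le\ell(\tau t)+Ct^{N-1}M(t)$. Since $\ell(t)\le C|s|t+Ct^{N-1}M(t)$, it follows that
$$g(t)\le C\tau^\gamma g(\tau t)+C\tau^{-1}M(t).$$
We fix $\tau\approx1$ so small that
\begin{equation}\label{eq:gM}
g(t)\le\tfrac12g(\tau t)+CM(t).
\end{equation}

Now fix $t_1\le\bar t$. For $t_1\le t\le\bar t$ define
$$\bar g(t)=\sup_{[\tau t_1,\,t]}g,\qquad\sigma_j(t)=\frac{t^\gamma\,\bar g(t)}{m_j(t)},\qquad e(t)=\frac1t\sum_j\min\bigl(\sigma_j(t),\sigma_j(t)^{-1}\bigr).$$
Since $\ell(t)\le t^{\gamma+1}\bar g(t)$, Lemma \ref{lem:arcs} gives
\begin{equation}\label{eq:error}
B(t)\,t^{-N-1}\le C\,\bar g(t)\,e(t).
\end{equation}
The function $\bar g$ is nondecreasing and $m_j$ is nonincreasing, so $t^{-\gamma}\sigma_j(t)$ is nondecreasing. Hence there is $t_*\in[t_1,\bar t\,]$ such that $\sigma_j(t)\le(t/t_*)^\gamma$ for $t_1\le t<t_*$ and $\sigma_j(t)\ge(t/t_*)^\gamma$ for $t_*<t\le\bar t$. Each arc therefore contributes at most $2/\gamma$ to the integral of $e$, and
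\begin{equation}\label{eq:summable}
\int_{t_1}^{\bar t}e(t)\,dt\le\frac8\gamma .
\end{equation}

Because $\ell$ is nondecreasing, $g\le Cg(t_1)$ on $[\tau t_1,t_1]$. On $[t_1,t]$ we use \eqref{eq:gM}, Proposition \ref{prop:mono}, \eqref{eq:Mg} and \eqref{eq:error}. Together these give
$$\bar g(t)\le\tfrac12\bar g(t)+Cg(t_1)+C\int_{t_1}^t\bar g(t')\,e(t')\,dt' .$$
By Gronwall's inequality and \eqref{eq:summable}, $g(\bar t\,)\le Cg(t_1)$. Finally $g(\bar t\,)\ge c$, because $\bar t\le C$ and $\ell(\bar t\,)\ge\max_{\overline\Omega}|y|\ge c$.
\end{proof}

\subsection{The global estimate}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Assume first that the data are smooth. Take $(X_2,Y_2)$ as the base point. Let $P=(X_1,Y_1)$ be a different point of $\Gamma$, and let $h$ be the value of $H$ at $P$. Apply the same rotation to both planes so that the major axis of $E_h$ is horizontal. Then $s(h)=0$, and Lemma \ref{lem:sections}(i) gives $|X_1|+|Y_1|\le Cr(h)$.

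By \eqref{eq:radius}, for $t=c\,r(h)$ with $c$ small we have $t\le\bar t$ and $D_t\subset\Gamma_h$. Proposition \ref{prop:growth} and \eqref{eq:box} now give
$$c\,r(h)^{N-1}\le\ell(t)\le Ch/r(h).$$
Hence $h\ge c\,r(h)^N\ge c(|X_1|+|Y_1|)^N$, which is \eqref{eq:main}. Since $h\le|X_1||Y_1|$, we obtain $|Y_1|\le C|X_1|^{\alpha_K}$ and $|X_1|\le C|Y_1|^{\alpha_K}$.

For general data, exhaust $\Omega$ and $\Lambda$ by smooth uniformly convex domains, and mollify and renormalize the densities. This preserves \eqref{eq:K}. The corresponding optimal maps satisfy \eqref{eq:main} with a uniform constant, so a subsequence converges locally uniformly. The limit is the gradient of a convex function and pushes $\mu$ forward to $\nu$. By Brenier's uniqueness theorem it is $T$.

Thus $T$ satisfies \eqref{eq:main} in $\Omega$, and it extends to a continuous injection of $\overline\Omega$ that also satisfies \eqref{eq:main}. The image is the support $\overline\Lambda$ of $\nu$. Optimality was shown in Section \ref{ex:checker}.
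\end{proof}

\subsection{The interior estimate}

\begin{proof}[Proof of Theorem \ref{thm:interior}]
Multiplying $u$ by a constant, we may assume $\kappa^{-1}\le\det D^2u\le\kappa$. In the plane such a solution is strictly convex and $C^1$ \cite{FigBook}. Fix a point of $U$ and a section $S\Subset U$ containing it. Let $u_j$ solve the Dirichlet problem in $S$ with the boundary values of $u$ and mollified right-hand side. The $u_j$ are smooth in $S$ and converge to $u$ in $C^1_{\rm loc}(S)$ \cite{FigBook}. In this proof, constants may depend on $u$ and $S$, but not on $j$.

Let $\Gamma$ be the graph of $\nabla u_j$ over a fixed compact convex neighborhood $S'\subset S$ of the point. Since $\nabla u$ is a homeomorphism onto an open set, there is $h_0>0$ with the following property. For large $j$, and for all base points in a fixed neighborhood of the point, the sublevel sets at height $h_0$ of $u_j$ and of its Legendre transform lie in the interiors of $S'$ and $\nabla u_j(S')$. The proof of Lemma \ref{lem:sections} involves only these convex sets. After shrinking $h_0$ and the neighborhood, the lemma and \eqref{eq:radius} therefore hold for $h\le h_0$.

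Outside $\Gamma_{h_0}$ we have $|z|\ge h_0/\max|f|$. So for a small fixed $t_0$, the set $D_{t_0}$ lies in $\Gamma_{h_0}$ and contains no boundary points. Then $B(t)=0$ for $t\le t_0$, and Proposition \ref{prop:mono} gives $M(t)\ge M(t_0)$. Also $M(t_0)\ge c$, because the equicontinuity of the $\nabla u_j$ shows that $X(D_{t_0})$ contains a disk of fixed radius.

Let $P=(X,Y)$ have $H=h$ small. Rotate as in the previous proof and take $t=c\,r(h)$, so that $D_t\subset\Gamma_h$. By \eqref{eq:mass},
$$c\,r(h)^N\le|X(D_t)|\le|\Gamma_h|\le Ch .$$
As before, $|Y|\le C|X|^{\alpha_K}$. Letting $j\to\infty$ proves the estimate. Optimality was shown in Section \ref{ex:checker}.
\end{proof}

\section{Uniform densities}\label{sec:log}

Let $\Omega$ and $\Lambda$ be arbitrary bounded convex domains with uniform densities, dilated so that $|\Omega|=|\Lambda|$. Constants may now depend on the domains. By Theorem \ref{thm:holder}, applied with $K=2$, the map $T$ is a strictly monotone homeomorphism of the closures. It is smooth in $\Omega$ \cite{Caf92a}, so the generator $f$ is holomorphic in the Jordan domain $D$.

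Parametrize $D$ conformally by the upper half-plane $\Hp=\{\zeta=t+i\eta:\eta>0\}$. We regard $X$, $Y$ and
$$F=df/dz=a+ib$$
as functions of $\zeta$. The maps $X$ and $Y$ extend continuously to the real axis, where they traverse $\partial\Omega$ and $\partial\Lambda$ counterclockwise.

We shall change coordinates by $X\mapsto AX$, $Y\mapsto A^{-T}Y$, with $A\in SL(2,\R)$. Since $JA^{-T}=AJ$, the vector $(z,-if)=X-iJY$ is multiplied by $A$. So the same parameter $\zeta$ is conformal in the new coordinates, and $-iF$ transforms by the M\"obius map by which $A$ acts on slopes. In particular, $A=J$ replaces $F$ by $1/F$.

By \eqref{eq:trace}, applied in rotated coordinates, $1/u_{ee}$ is a positive harmonic function of $\zeta$ for every unit vector $e$. By Harnack's inequality, $\tr DT$ changes by a bounded factor over a bounded hyperbolic distance.

\subsection{The boundary condition}
For $t\in\R$, let $L_1(t)$ be the direction of the forward tangent line to $\partial\Omega$ at $X(t)$. Let $L_2(t)$ be the direction perpendicular to the forward tangent line to $\partial\Lambda$ at $Y(t)$. Under the change of coordinates above, both lines are transformed by $A$. By convexity, both turn counterclockwise as $t$ increases. In particular they have one-sided limits at every point.

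\begin{lem}\label{lem:slopes}
For almost every $t$, at least one of the lines $L_1(t)$, $L_2(t)$ is not vertical, and $b(t)$ is a convex combination of the finite slopes of these lines.
\end{lem}

\begin{proof}
The boundary values of $z$ and $f$ have bounded variation. By the facts recalled in Section \ref{sec:prelim}, for almost every $t$ we have $\dot x+i\dot q\ne0$ and $F=(\dot p+i\dot y)/(\dot x+i\dot q)$, where the dot denotes $d/dt$. Hence
$$b=\frac{\dot x\dot y-\dot p\dot q}{\dot x^2+\dot q^2}.$$
If $\dot x\ne0$, then $\dot y/\dot x$ is the slope of $L_1$. If $\dot q\ne0$, then $-\dot p/\dot q$ is the slope of $L_2$.
\end{proof}

Fix a boundary point, and choose the parametrization so that it corresponds to $t=0$. A line that turns counterclockwise away from the vertical has negative slope. So Lemma \ref{lem:slopes} shows that, in each fixed coordinate system, there are $\beta\ge0$ and $\delta>0$ such that
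\begin{equation}\label{eq:onesided}
b\le\beta\quad\text{a.e.\ on }(0,\delta),\qquad b\ge-\beta\quad\text{a.e.\ on }(-\delta,0).
\end{equation}

\begin{lem}\label{lem:hardy}
Let $F=a+ib$ be holomorphic in $\Hp$ with $a>0$. Let $\beta\ge0$ and $0<\eta\le\delta$. The following hold with an absolute constant $C$.
\begin{enumerate}[label=(\roman*)]
\item If \eqref{eq:onesided} holds, then $|b(i\eta)|\le\beta+Ca(i\eta)$.
\item If $b(t)-b(-t)\le2\beta$ for a.e.\ $t\in(0,\delta)$, then
$$a(i\eta)\le Ca(i\delta)+C\beta\log(2\delta/\eta).$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) The harmonic function $\arg(F-i\beta)$ takes values in $(-\frac\pi2,\frac\pi2)$ and is nonpositive almost everywhere on $(0,\delta)$. This interval has harmonic measure at least $\frac14$ from $i\eta$. So $\arg(F(i\eta)-i\beta)\le3\pi/8$, which bounds $b(i\eta)$ from above. The lower bound is symmetric.

(ii) Put $\tilde F(\zeta)=F(\zeta)+\overline{F(-\bar\zeta)}$. It has positive real part, and it equals $2a$ on the imaginary axis. In the first quadrant, the bounded harmonic function $\arg(\tilde F-2i\beta)$ is nonpositive on the imaginary axis and almost everywhere on $(0,\delta)$. It is therefore at most $\frac\pi2$ times the harmonic measure of $(\delta,\infty)$, which is $1-\frac1\pi\arg(\zeta^2-\delta^2)$. For $|\zeta|\le\delta/2$ this gives
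$$\arg(\tilde F-2i\beta)\le\min\bigl(\pi/4,\ Ct\eta/\delta^2\bigr).$$
By Harnack's inequality, $\Rea\tilde F\le Ca(i\delta)\delta/\eta$ in the same quarter disk. Hence
$$V:=\Ima\tilde F-Ca(i\delta)\,t/\delta\le2\beta$$
there.

The function $V$ is harmonic and vanishes on the imaginary axis. For $\eta\le\delta/4$, a barrier in the right half-disk of radius $\eta/2$ centered at $i\eta$ gives $V_t(i\eta)\le C\beta/\eta$. By the Cauchy--Riemann equations,
$$-2\frac{d}{d\eta}a(i\eta)=\partial_t\Ima\tilde F(i\eta)\le\frac{Ca(i\delta)}\delta+\frac{C\beta}\eta .$$
We integrate this up to $\delta/4$ and use Harnack's inequality on $[\delta/4,\delta]$.
\end{proof}

\subsection{The estimate in the conformal parameter}
We begin with the radius that ends at the fixed boundary point.

\begin{lem}\label{lem:radial}
For small $\eta$ we have $\tr DT(i\eta)\le C\log(1/\eta)$, where $C$ may depend on the boundary point.
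\end{lem}

\begin{proof}
Suppose that $\tr DT(i\eta_n)/\log(1/\eta_n)\to\infty$ along a sequence $\eta_n\to0$. By \eqref{eq:trace}, the points $-iF(i\eta_n)$ leave every compact subset of the lower half-plane. A subsequence converges to a point of $\R\cup\{\infty\}$. A rotation of coordinates, which preserves the trace, moves this point to $\infty$. So we may assume $|F(i\eta_n)|\to\infty$.

By \eqref{eq:onesided} and Lemma \ref{lem:hardy}(i), $|F(i\eta_n)|\le Ca(i\eta_n)$ for large $n$. Then \eqref{eq:trace} and Lemma \ref{lem:hardy}(ii) give $\tr DT(i\eta_n)\le Ca(i\eta_n)\le C\log(1/\eta_n)$, a contradiction.
\end{proof}

The next lemma is a one-sided form of obliqueness. Obliqueness for general planar convex domains also plays a central role in \cite{SY}.

\begin{lem}\label{lem:oblique}
We have $L_1(0+)\ne L_2(0+)$ and $L_1(0-)\ne L_2(0-)$.
\end{lem}

\begin{proof}
Suppose $L_1(0+)=L_2(0+)$, and rotate so that this line is vertical. Then all the finite slopes tend to $-\infty$ as $t\downarrow0$. By Lemma \ref{lem:slopes} and \eqref{eq:onesided}, $b(t)-b(-t)\le-\pi$ for almost every small $t>0$.

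The function $\log(1+i/\zeta)$ has positive real part in $\Hp$, and its imaginary part on the real axis is $\arctan(1/t)$. So Lemma \ref{lem:hardy}(ii) applies to $F+\log(1+i/\zeta)$ with $\beta=0$. It shows that $a(i\eta)+\log(1+1/\eta)$ stays bounded as $\eta\to0$. This is impossible, since $a>0$. The left limits are treated in the same way.
\end{proof}

\begin{prop}\label{prop:conformal}
For all $\zeta=t+i\eta$ in a neighborhood of $0$ in $\Hp$, we have $\tr DT(\zeta)\le C\log(1/\eta)$.
\end{prop}

\begin{proof}
If $|t|\le\eta$, this follows from Lemma \ref{lem:radial} and Harnack's inequality. Suppose $0<\eta<t$; the case $t<-\eta$ is symmetric.

For small $t$, the lines $L_1$ and $L_2$ on $(0,2t)$ are close to their limits at $0+$, and these limits are distinct. Choose $A\in SL(2,\R)$, with norm bounded independently of $t$, that makes one of $L_1(t),L_2(t)$ horizontal and the other vertical. Replacing $A$ by $JA$ if necessary, we may assume $|F(\zeta)|\ge1$ in the new coordinates. This change of coordinates alters $\tr DT$ by a bounded factor.

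If $t$ is small enough, the line that is horizontal at $t$ has slope in $[-\frac12,\frac12]$ throughout $(0,2t)$. The other line is nearly vertical there. Its finite slopes are negative on $(t,2t)$ and positive on $(0,t)$. By Lemma \ref{lem:slopes}, condition \eqref{eq:onesided} holds about the point $t$, with $\beta=\frac12$ and $\delta=t$.

Lemma \ref{lem:hardy}(i) gives $|F(\zeta)|\le\frac12+Ca(\zeta)$, and so $|F(\zeta)|\le Ca(\zeta)$. By \eqref{eq:trace} and Lemma \ref{lem:hardy}(ii),
$$\tr DT(\zeta)\le Ca(\zeta)\le C\tr DT(t+it)+C\log(2t/\eta).$$
By the first case, $\tr DT(t+it)\le C\log(1/t)$. This completes the proof.
\end{proof}

\subsection{Return to the source domain}
Let $d_D$ be the hyperbolic distance in $D$, and let $z_*\in D$ correspond to the centroid $X_*$ of $\Omega$. Covering $\partial D$ by finitely many of the neighborhoods in Proposition \ref{prop:conformal}, we obtain
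\begin{equation}\label{eq:hyperbolic}
\tr DT\le C\bigl(1+d_D(z,z_*)\bigr)\qquad\text{in }D .
\end{equation}

\begin{lem}\label{lem:chain}
For $z\in D$ we have $d_D(z,z_*)\le C\log\bigl(C/\dist(X(z),\partial\Omega)\bigr)$.
\end{lem}

\begin{proof}
Take the point $P_0\in\Gamma$ that corresponds to $z$ as the base point, so that $z=0$. Let $d=\dist(0,\partial\Omega)$. Put $h_k=2^{-k}\bar h$, and let $X_k$ be the centroid of $S_{h_k}$. Since $S_{\bar h}=\overline\Omega$, we have $X_0=X_*$. By Lemma \ref{lem:sections}(ii), there is $n\le C\log(C/d)$ with $E_{h_n}\subset B_d$. Redefine $X_{n+1}=0$.

For $0\le k\le n$, the segment $I_k=[X_k,X_{k+1}]$ lies in $S_{h_k}$. By Lemma \ref{lem:sections}(i), (ii) and convexity, $I_k+cE_{h_k}\subset\Omega$. Let $P\in\Gamma$ lie over a point of $I_k$. By Lemma \ref{lem:sections}(iii) and \eqref{eq:radius}, $|z(P)|\le Cr(h_k)$, and $E_{h_k}(P)$ is comparable to $E_{h_k}$.

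Now apply Lemma \ref{lem:sections}(i), (ii) at the base point $P$. They show that every boundary point $P'$ of $\Gamma$ satisfies $H(P,P')\ge ch_k$. By \eqref{eq:radius} at the base point $P$, it follows that $|z(P')-z(P)|\ge c\,r(h_k)$.

So the image of $I_k$ in $D$ is a connected subset of a disk of radius $Cr(h_k)$, and it stays at distance at least $c\,r(h_k)$ from $\partial D$. It is covered by a bounded number of disks of radius $c\,r(h_k)/2$ centered on it. Its hyperbolic diameter is therefore at most $C$. Summing over $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Estimate \eqref{eq:loghess} follows from \eqref{eq:hyperbolic} and Lemma \ref{lem:chain}.

Let $X_1,X_2\in\overline\Omega$ with $\delta=|X_1-X_2|\le\frac12$, and put $X_i^\tau=X_i+\tau(X_*-X_i)$. By convexity, the segment $[X_1^\tau,X_2^\tau]$ is at distance at least $c\tau$ from $\partial\Omega$. Integrating \eqref{eq:loghess} along the polygonal path $X_1,X_1^\delta,X_2^\delta,X_2$ gives
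$$|T(X_1)-T(X_2)|\le C\int_0^\delta\log\frac C\tau\,d\tau+C\delta\log\frac C\delta\le C\delta\log\frac C\delta .$$
For $\delta>\frac12$ the bound \eqref{eq:loglip} is trivial. Sharpness was shown in Section \ref{ex:squares}.
\end{proof}

\end{document}
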